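\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Qprec}{\ensuremath{\mathrm{Q}\,|\,\mathrm{prec}\,|\,C_{\max}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title{A $(\log m)^{1/4-\epsilon}$ Lower Bound for Precedence-Constrained
Scheduling on Related Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that the makespan of precedence-constrained jobs on $m$ related
machines cannot be approximated in polynomial time within
$(\log m)^{1/4-\epsilon}$, for any $\epsilon>0$, unless NP has
quasi-polynomial time algorithms. The bound holds for unit jobs, with or
without preemption, and also for the total completion time. Earlier
super-constant lower bounds for this problem rested on problem-specific
conjectures, and the best published guarantee is $O(\log m/\log\log m)$.

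The result comes from a quantitative form of the $k$-partite hypothesis of
Bazzi and Norouzi-Fard. We show that the bipartite case with constant
parameters implies the case of $k$ layers and $k$ blocks, through a
deterministic reduction of size $N^{O(k^{4+\epsilon})}$. The bipartite case
follows from the recent NP-hardness of uniform sparsest cut.
\end{abstract}

\section{Introduction}
Jobs with precedence constraints are to be processed on $m$ machines so that
the last one finishes as early as possible. If the machines are identical,
list scheduling comes within a factor $2$ of the optimum~\cite{Gra66}. If they
are \emph{related}, meaning that each has its own speed, the problem is denoted
\Qprec{} and the known guarantees are much weaker. Chudak and
Shmoys~\cite{CS99} and Chekuri and Bender~\cite{CB01} gave
$O(\log m)$-approximations, and Li~\cite{Li20} improved the ratio to
$O(\log m/\log\log m)$. Whether the ratio has to grow with $m$ is among the
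open problems collected by Schuurman and Woeginger~\cite{SW99} and by
Williamson and Shmoys~\cite{WS11}.

The strongest lower bounds in this area start from a promise problem on graphs.
Under a variant of the Unique Games Conjecture, Bansal and Khot~\cite{BK09}
showed that it is hard to tell whether a bipartite graph can be cut into
ordered blocks with no edge going backwards, or has an edge between any two
large sets. This gives a lower bound of $2-\epsilon$ for the weighted
completion time on one machine~\cite{BK09} and for the makespan on identical
machines~\cite{Sve11}. Bazzi and Norouzi-Fard~\cite{BN15} conjectured the same
hardness for graphs with $k$ layers and showed that it excludes every constant
ratio for \Qprec. In their reduction each layer gets its own class of machines.
Ordered blocks let all classes work at the same time, while expansion forces
them to work one after another. From the bipartite case they could derive only
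a version in which a small part of each layer lies outside the blocks. This
does not suffice for scheduling, because a few late jobs in one layer may delay
most of the next.

Recently, uniform sparsest cut was shown to be NP-hard to approximate within
any constant~\cite{Ope26}. From a refined form of this result, recorded by
Bonnet~\cite{Bon26}, Jansen and Ohnesorge~\cite{JO26} obtained a layered-graph
property in the spirit of the conjecture, and with it NP-hardness of
$2-\epsilon$ on identical machines. Their construction has a fixed number of
layers. For a bound that grows with $m$ the number of layers must grow, and the
strength of the bound is decided by how fast the graph grows with it.

\paragraph{Our results}
We give a construction in which the logarithm of the size grows like
$k^{4+\epsilon}$. It has two consequences.
\begin{enumerate}
\item The approximation ratio for \Qprec{} must grow like a power of $\log m$.
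\item The $k$-partite hypothesis of~\cite{BN15} follows from its own case
$k=2$, with explicit bounds for all parameters (Theorem~\ref{thm:kpartite}).
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $0<\epsilon<1/4$. Unless
$\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log N)^{O(1)}})$, no polynomial-time
algorithm approximates \Qprec{} within a factor of $(\log m)^{1/4-\epsilon}$.
This remains true if all jobs have unit size, if preemption is allowed, and if
the objective is the total completion time $\sum_jC_j$.
\end{theorem}

With constant parameters the reduction takes polynomial time. We record the
outcome as a by-product, and do not claim priority over~\cite{JO26} for
hardness with a fixed number of layers.

\begin{corollary}\label{cor:const}
The $k$-partite hypothesis of~\cite{BN15} is true, and \Qprec{} is NP-hard to
approximate within any constant factor.
\end{corollary}

A vertex of our graph contains a word of $d$ \emph{atoms}. In the YES case some
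atoms are \emph{active}, and the position of a vertex in the order is governed
by the number of active atoms in its word. Scoring words in this way is as
in~\cite{JO26}. The exponent $1/4$ comes from two further ideas.

First, we make active atoms rare. About a $k^{-2}$ fraction of the atoms is
active and $d$ is about $k^4$, so the score spreads over about $k$ values. To
connect any two large sets of words, one must be able to replace about
$\sqrt d\approx k^2$ atoms. We allow a replacement only through a random
\emph{mask}. In the NO case a mask offers enough choice to connect the sets. In
the YES case it offers an active atom with probability only about $k^{-2}$, so
a typical step between layers barely changes the score.

Second, we control the atypical steps. If a vertex forgot the masks used in
earlier layers, it would have ancestors for which all of them were active. If
it remembered them exactly, the record could be used to split the graph in the
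NO case too. We let it remember them up to one step in a low-degree expander
per layer. This restores expansion. It also leaves each vertex with so few
possible histories that even the worst of them is usually harmless.

\paragraph{Further Related Work}
Lenstra and Rinnooy Kan~\cite{LR78} proved NP-hardness of $4/3-\epsilon$ on
identical machines, and related machines inherit this bound and those
of~\cite{Sve11,JO26}. Davies et al.~\cite{DKR22} derived polylogarithmic
hardness for \Qprec{} from conjectured polynomial hardness of a problem in
which every job has a prescribed machine. The lower bounds proved for that
problem are polylogarithmic; see Guruswami, Ren and Tang~\cite{GRT26}. Khot and
Saket~\cite{KS16} proved hardness of bipartite expansion for small sets, a
statement of the same kind as our Lemma~\ref{lem:sparse} but with different
parameters. Our soundness proofs use Marton's method of coupling two sets one
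coordinate at a time~\cite{Mar86}. The bound on the worst history is the usual
first-moment estimate for a branching random walk.

\paragraph{Outline}
Section~\ref{sec:prelim} states the bipartite result and the probabilistic
tools. Section~\ref{sec:kpartite} constructs the $k$-partite graph,
Section~\ref{sec:sched} turns it into a scheduling instance, and
Section~\ref{sec:disc} discusses the remaining gap. Appendix~\ref{app:bip}
derives the bipartite result from the hardness of sparsest cut.

\section{Preliminaries}\label{sec:prelim}
In \Qprec{} a machine of speed $s$ performs $s$ units of work per unit of time,
and a job may start only when all its predecessors are complete. With
preemption a job may be interrupted and moved to another machine, but it never
runs on two machines at once.

We write $[Q]=\{0,\dots,Q-1\}$. The \emph{density} of a subset $S$ of a finite
set $Z$ is $|S|/|Z|$. A bipartite graph is \emph{$\delta$-mixing} if any two
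sets of density at least $\delta$ on opposite sides are joined by an edge. In
every reduction the input is a 3CNF formula of size $N\ge2$, and the YES case
is the case in which it is satisfiable.

\begin{theorem}\label{thm:bip}
For all $\theta,\delta>0$ there is a deterministic polynomial-time reduction
from 3SAT to bipartite graphs $H=(U,W,E)$ with the following properties.
\begin{itemize}
\item YES Case: some $X\subseteq U$ has density within $\theta$ of $1/2$, and
its neighbourhood has density at most $1/2+\theta$.
\item NO Case: $H$ is $\delta$-mixing.
\end{itemize}
\end{theorem}
Under their variant of the Unique Games Conjecture, this is the two-block case
of the theorem of Bansal and Khot~\cite{BK09}. Appendix~\ref{app:bip} proves it
unconditionally from~\cite{Ope26,Bon26}. The rest of the paper uses it as a
black box, with constant $\theta$ and $\delta$.

For a distribution $p$ on a finite set $Z$, let
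$\KL(p)=\sum_zp(z)\ln(|Z|p(z))$ and $\|p\|=|Z|\max_zp(z)$. We use four standard
facts.
\begin{description}
\item[(F1)] Given distributions $p,q$ on the two sides of a bipartite graph,
there is a coupling under which the probability of a non-edge is
$\max\,(p(S)+q(T)-1)$, the maximum being over all $S,T$ not joined by an edge.
This is the max-flow min-cut theorem. Note that
$p(S)+q(T)-1\le\min\{p(S),q(T)\}$.
\item[(F2)] The total variation distance from $p$ to the uniform distribution
is at most $\sqrt{\KL(p)/2}$. For every real function $f$ we have
$\E_pf\le\KL(p)+\ln\E e^f$, where the last expectation is uniform.
\item[(F3)] A binomial variable of variance $\sigma^2$ takes each value with
probability $O(1/\sigma)$. If its mean is $\mu$ and $0\le y\le\mu$, it exceeds
$\mu+y$ with probability at most $e^{-y^2/(3\mu)}$.
\item[(F4)] For $0<\delta\le1/2$ there is $D=\delta^{-O(1)}$ such that, on any
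set whose size is a perfect square, one can construct in polynomial time a
$D$-regular multigraph with an edge between any two sets of density at least
$\delta$. Take a power of the Gabber--Galil graph~\cite{GG81} and apply the
expander mixing lemma; see~\cite{HLW06}.
\end{description}

The next lemma describes how we sample from a dense set.

\begin{lemma}\label{lem:expose}
Let $T$ have density at least $\delta$ in a finite product set. A random
process fixes coordinates in a sequence of steps, and the past determines which
new coordinate, if any, is fixed in step $j$. Suppose that, given the whole
past, this coordinate has the law $p_j$ that it has in a uniform element of $T$
agreeing with the coordinates fixed so far. Put $\KL(p_j)=\|p_j\|=0$ if step
$j$ fixes nothing. Then the fixed coordinates always extend to an element of
$T$, and
\[
\sum_j\E\,\KL(p_j)\le\ln(1/\delta),\qquad \E\|p_j\|\le1/\delta\quad
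\text{for every }j.
\]
\end{lemma}
\begin{proof}
Let $\rho_j$ be the density of $T$ among the points that agree with the
coordinates fixed in the first $j$ steps. If step $j$ assigns the value $z$,
then $p_j(z)$ is $\rho_j/\rho_{j-1}$ times the uniform probability of $z$.
Hence $\rho_j>0$ and $\|p_j\|\le1/\rho_{j-1}$. Conditionally on the past,
$\E\ln(\rho_j/\rho_{j-1})=\KL(p_j)$ and $\E[1/\rho_j]\le1/\rho_{j-1}$. Both
bounds follow, since $\rho_0\ge\delta$ and $\rho_j\le1$. \qed
\end{proof}

\begin{lemma}\label{lem:product}
Let $H$ be a bipartite graph with sides $U,W$, and let $a,c\ge0$. Suppose that
\[
p(S)+q(T)-1\le a+c\,(\KL(p)+\KL(q))
\]
for all distributions $p$ on $U$ and $q$ on $W$ and all $S,T$ not joined by an
edge. Then any two subsets of $U^r$ and $W^r$ of density at least $\delta$
contain words that are adjacent in all but at most $ar+2c\ln(1/\delta)$
coordinates.
\end{lemma}
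\begin{proof}
Generate one element of each subset coordinate by coordinate, as in
Lemma~\ref{lem:expose}. In each step couple the two conditional laws by (F1).
The expected number of non-adjacent coordinates is at most
$ar+2c\ln(1/\delta)$. \qed
\end{proof}

\section{Structured $k$-partite Problem}\label{sec:kpartite}
This section proves our structural result.

\begin{theorem}\label{thm:kpartite}
For every $\xi>0$ there are a constant $C$ and a deterministic algorithm as
follows. It receives a formula of size $N$, integers $k,Q\ge2$, and reciprocals
$\epsilon,\delta$ of positive integers. With
$\Lambda=\max\{k,Q,1/\delta\}/\epsilon$, it runs in time
$N^{C\Lambda^{4+\xi}}$. It outputs a graph with layers $V_1,\dots,V_k$ of a
common size $n$, and with edges only between consecutive layers, such that:
\begin{itemize}
\item YES Case: each $V_i$ has a partition into blocks $V_{i,j}$, $j\in[Q]$,
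where
\begin{itemize}
\item no edge joins $V_{i,j}$ to $V_{i+1,j'}$ when $j'<j$;
\item $|V_{i,j}|\le(1+\epsilon)n/Q$ for all $i$ and $j$.
\end{itemize}
\item NO Case: the graph between $V_i$ and $V_{i+1}$ is $\delta$-mixing for all
$i<k$.
\end{itemize}
\end{theorem}
The hypothesis of~\cite{BN15} asks for the same statement with constant
parameters and with $|V_{i,j}|\ge(1-\epsilon)n/Q$. It follows by applying the
theorem with $\epsilon/Q$ in place of $\epsilon$.

\subsection{Atoms and Masks}
We first make the set $X$ of Theorem~\ref{thm:bip} sparse, while keeping its
neighbourhood almost as sparse.

\begin{lemma}\label{lem:sparse}
Fix $\zeta\in(0,1)$. Given a formula and a number $R=2^r$ with $r\ge1$ an
integer, one can construct in time $N^{O(r)}$ a bipartite graph with sides $\A$
and $\B$ such that:
\begin{itemize}
\item YES Case: some $\A^*\subseteq\A$ has density
$\beta\in[R^{-1-\zeta},R^{-1+\zeta}]$, and its neighbourhood $\B^*$ has density
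$\gamma\le R^{-1+\zeta}$.
\item NO Case: the graph is $R^{-3}$-mixing.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h_2$ be the binary entropy function. Choose $\theta\in(0,1/2)$ so small
that
\[
\tfrac12-\theta\ge2^{-1-\zeta}\qquad\text{and}\qquad
2^{h_2(\theta)}(\tfrac12+\theta)^{1-\theta}\le2^{-1+\zeta}.
\]
Take $H=(U,W,E)$ from Theorem~\ref{thm:bip} with parameters $\theta$ and
$\delta_0=2^{-7/\theta}$. Put $\A=U^r$ and $\B=W^r$. Join two words if they are
adjacent in $H$ in all but at most $\theta r$ coordinates.

In the YES case let $\A^*=X^r$, whose density is in the stated range. A
neighbour of $\A^*$ has at most $\theta r$ coordinates outside the
neighbourhood of $X$. Hence
$\gamma\le2^{h_2(\theta)r}(1/2+\theta)^{(1-\theta)r}\le R^{-1+\zeta}$.

In the NO case, of any two sets not joined in $H$, one has density below
$\delta_0$. For such a set $S$, (F2) with $f=\ln(1/\delta_0)\mathbf 1_S$ gives
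$p(S)\le(\KL(p)+\ln2)/\ln(1/\delta_0)$. So Lemma~\ref{lem:product} applies with
$c=1/\ln(1/\delta_0)$ and $a=c\ln2$. For sets of density at least $2^{-3r}$ it
gives two words with at most $7rc\ln2=\theta r$ non-adjacent coordinates. \qed
\end{proof}

We call the elements of $\A$ \emph{atoms} and those of $\B$ \emph{masks}. A
mask \emph{covers} the atoms adjacent to it. In the YES case the elements of
$\A^*$ and $\B^*$ are \emph{active}, so a mask that covers an active atom is
active.

\begin{definition}
Let $F,G\in\A^d$ and $u\in\B^b$. We write $F\preceq(G,u)$ if the positions $j$
with $F_j\ne G_j$ can be assigned distinct indices $l(j)$ such that $u_{l(j)}$
covers $F_j$.
\end{definition}

In the NO case, about $\sqrt d$ masks make this relation mixing.

\begin{lemma}\label{lem:insert}
Let $0<\delta\le1/2$ and $b\ge4\sqrt{2d\ln(1/\delta)}$, and suppose that the
graph between $\A$ and $\B$ is $\eta$-mixing with $\eta\le\delta/(8d)$. If
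$S\subseteq\A^d$ and $T\subseteq\A^d\times\B^b$ have density at least $\delta$,
then $F\preceq(G,u)$ for some $F\in S$ and $(G,u)\in T$.
\end{lemma}
\begin{proof}
We generate $F$ and $(G,u)$ together in rounds $j=1,\dots,d$. Let $p_j$ be the
law of $F_j$ in a uniform element of $S$ that agrees with the coordinates of
$F$ fixed so far. Let $q_j$ be the corresponding law of $G_j$ for $T$, given
all coordinates of $G$ and $u$ fixed so far. Let $\tau_j$ be the total
variation distance between $p_j$ and $q_j$.

With probability $1-\tau_j$, draw $F_j=G_j$ from $\min\{p_j,q_j\}/(1-\tau_j)$.
Otherwise call the round a \emph{mismatch}, draw $G_j$ from
$(q_j-p_j)_+/\tau_j$, and put $p'=(p_j-q_j)_+/\tau_j$. If $u$ still has an
unfixed coordinate, let $u_l$ be the first one. Let $q'$ be its conditional law
in $T$ given all fixed coordinates, now including $G_j$, and draw $(F_j,u_l)$
from the coupling of $p'$ and $q'$ in (F1). If $u$ has no unfixed coordinate,
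draw $F_j$ from $p'$.

Given the history before round $j$, the atoms $F_j$ and $G_j$ have laws $p_j$
and $q_j$. Given also $G_j$ and the occurrence of a mismatch, $u_l$ has law
$q'$. So Lemma~\ref{lem:expose} applies to $S$ with one step per round, and to
$T$ with two steps per round. In particular $F\in S$, and the remaining masks
can be chosen so that $(G,u)\in T$.

By (F2), Lemma~\ref{lem:expose} and the Cauchy--Schwarz inequality, the
expected number of mismatches is
\[
\sum_j\E\tau_j\le\sum_j\E\Big(\sqrt{\KL(p_j)/2}+\sqrt{\KL(q_j)/2}\Big)
\le\sqrt{2d\ln(1/\delta)}\le b/4 .
\]
Thus there are more than $b$ mismatches with probability at most $1/4$.

Consider a mismatch that fixes a mask $u_l$. Of any two sets not joined by an
edge, one has density below $\eta$. By (F1), $u_l$ therefore fails to cover
$F_j$ with conditional probability at most $\eta(\|p'\|+\|q'\|)$. Since
$\tau_j\|p'\|\le\|p_j\|$, Lemma~\ref{lem:expose} bounds the unconditional
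probability of such a failure in round $j$ by $2\eta/\delta$. Over all rounds
this adds up to at most $2d\eta/\delta\le1/4$.

With probability at least $1/2$, every mismatch thus receives its own mask and
this mask covers $F_j$. Then $F\preceq(G,u)$. \qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kpartite}}
\subsubsection{Reduction}
Fix $\zeta\in(0,1/8)$ with $4/(1-4\zeta)<4+\xi$. By decreasing $\epsilon$ we
may assume that $\Lambda$ exceeds any given constant depending on $\xi$; this
affects only $C$. Asymptotic notation refers to $\Lambda\to\infty$.

Let $R=2^r$ be the least power of two with $R^{1/2-2\zeta}\ge\Lambda$, and take
$\A$ and $\B$ from Lemma~\ref{lem:sparse}. Put $d=R^2$, and let $b$ be the
least even integer with $b\ge4\sqrt{2d\ln(2/\delta)}$. Then
$b=O(R\sqrt{\log\Lambda})$.
\begin{itemize}
\item Define sets of \emph{histories} by letting $\Omega_1$ be a single point
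and $\Omega_{i+1}=\B^b\times\Omega_i$.
\item Since $b$ is even, $|\Omega_i|$ is a perfect square. Put on $\Omega_i$
the $D$-regular multigraph of (F4) for density $\delta/2$, and write $\sim$ for
adjacency in it. We have $\ln D=O(\log\Lambda)$.
\item Let $V_i=\A^d\times\Omega_i$. Join $(F,\omega)\in V_i$ to
$(G,u,\omega')\in V_{i+1}$ if and only if
\[
F\preceq(G,u)\qquad\text{and}\qquad\omega\sim\omega'.
\]
\end{itemize}
To make the layers equally large, replace each vertex of $V_i$ by
$|\B|^{b(k-i)}$ copies with the same neighbours. This preserves block densities
and mixing, so we ignore it below.

As $R\ge\Lambda^2$ and $k\le\Lambda$, we have $kb=O(d)$. Each layer therefore
has $N^{O(rd)}$ vertices, and
$rd=O(\Lambda^{4/(1-4\zeta)}\log\Lambda)=O(\Lambda^{4+\xi})$. Testing $\preceq$
is a bipartite matching problem, so the running time is as claimed.

\subsubsection{Completeness}
Let $c(F)$ be the number of active atoms in $F$, and $c(u)$ the number of
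active masks in $u$. If $F\preceq(G,u)$, then
\begin{equation}\label{eq:step}
c(F)\le c(G)+c(u),
\end{equation}
because each active $F_j\ne G_j$ has its own active mask. Define the
\emph{penalty} of a history by $\pi_1=0$ and
\[
\pi_{i+1}(u,\omega')=c(u)+\max_{\omega\sim\omega'}\pi_i(\omega).
\]
Give the vertex $(F,\omega)\in V_i$ the \emph{score} $c(F)+\pi_i(\omega)$. By
\eqref{eq:step}, the score does not decrease along any edge from $V_i$ to
$V_{i+1}$. This holds for all edges without exception. It remains to cut the
scores into intervals that are balanced in every layer.

\emph{Penalties are small.} For uniform $u$ we have
$\E e^{c(u)}=(1+(e-1)\gamma)^b\le e^{2b\gamma}$. In a uniform history
$(u,\omega')$ the two parts are independent. Bounding the maximum by a sum over
the $D$ neighbours and using regularity, we get
\[
\E e^{\pi_{i+1}}\le e^{2b\gamma}\cdot D\cdot\E e^{\pi_i}.
\]
Put $P=k(\ln D+2b\gamma)+\ln(8\Lambda)$. Markov's inequality gives, for every
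$i\le k$,
\begin{equation}\label{eq:penalty}
\Pr[\pi_i>P]\le\frac1{8\Lambda}\le\frac{\epsilon}{8Q}.
\end{equation}

\emph{Counts are spread out.} In a uniform vertex of $V_i$, the count $Z=c(F)$
is binomial with parameters $d$ and $\beta$, and is independent of the penalty.
Its mean $\mu=d\beta$ satisfies $\mu\le d/2$ and
$\sqrt\mu\ge R^{1/2-\zeta/2}\ge\Lambda R^{3\zeta/2}$. Since
$k,Q\le\epsilon\Lambda$ and $b\gamma=O(R^\zeta\sqrt{\log\Lambda})$, we have
$P=O(\epsilon\Lambda R^\zeta\log\Lambda)$. Hence
\begin{equation}\label{eq:small}
\frac{P\sqrt{\log\Lambda}}{\sqrt\mu}=o(\epsilon)\qquad\text{and}\qquad
\frac{Q}{\sqrt\mu}=o(\epsilon).
\end{equation}
Write $f(\ell)=\Pr[Z=\ell]$. Cutting at the quantiles of $Z$ partitions the
integers into consecutive intervals $I_0,\dots,I_{Q-1}$ with
\[
\Pr[Z\in I_j]\le\frac1Q+\max_\ell f(\ell)=\frac{1+o(\epsilon)}Q ,
\]
by (F3) and \eqref{eq:small}. Let $V_{i,j}$ consist of the vertices of $V_i$
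with score in $I_j$. Then no edge goes to an earlier block.

\emph{A small shift keeps the blocks balanced.} Let
$y=\sqrt{3\mu\ln(8\Lambda)}$. Then $P\le y=o(\mu)$, and (F3) gives
$\Pr[Z>\mu+y]\le\epsilon/(8Q)$. For $0\le\ell\le\mu+2y-1$,
\[
\frac{f(\ell)}{f(\ell+1)}=\frac{\ell+1}{\mu}\cdot\frac{d-\mu}{d-\ell}
\le1+O(y/\mu).
\]
So for integers $0\le\ell\le\mu+y$ and $0\le s\le P$, \eqref{eq:small} gives
\[
f(\ell)\le e^{O(Py/\mu)}f(\ell+s)=(1+o(\epsilon))f(\ell+s).
\]
Summing over $\ell$ with $\ell+s\in I_j$ yields
$\Pr[Z+s\in I_j]\le(1+o(\epsilon))/Q+\epsilon/(8Q)$. Conditioning on the
penalty and using \eqref{eq:penalty}, we find that $V_{i,j}$ has density at
most
\[
\frac{1+o(\epsilon)}Q+\frac{\epsilon}{4Q}\le\frac{1+\epsilon}Q .
\]

\subsubsection{Soundness}
Let $S\subseteq V_i$ and $T\subseteq V_{i+1}$ have density at least $\delta$.
For $\omega\in\Omega_i$ put
\[
S_\omega=\{F:(F,\omega)\in S\},\qquad T_\omega=\{(G,u):(G,u,\omega)\in T\}.
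\]
At least a $\delta/2$ fraction of the sets $S_\omega$ have density at least
$\delta/2$, and the same holds for the sets $T_\omega$. By (F4) there are
$\omega\sim\omega'$ such that both $S_\omega$ and $T_{\omega'}$ have density at
least $\delta/2$. Since $R\ge\Lambda^2\ge16/\delta$, we have
$R^{-3}\le(\delta/2)/(8d)$. Lemma~\ref{lem:insert}, applied with $\delta/2$,
gives $F\in S_\omega$ and $(G,u)\in T_{\omega'}$ with $F\preceq(G,u)$. The
vertices $(F,\omega)\in S$ and $(G,u,\omega')\in T$ are adjacent. \qed

\section{Lower Bounds for Scheduling Problems}\label{sec:sched}
\subsection{Makespan}
We adapt the reduction of~\cite{BN15}. That reduction uses $n^{\Theta(k)}$
machines, which would cost an extra factor $k$ in $\log m$. Ours runs a whole
block in parallel, so the ratio between consecutive speeds need only be
polynomial in $k$.

\subsubsection{Reduction}
Let $k\ge4$, and apply Theorem~\ref{thm:kpartite} with $Q=k$, $\epsilon=1$ and
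$\delta=1/4$, so that $\Lambda=k$. By copying vertices, assume that $4k$
divides $n$. Put $M=2n/k$ and $s=2k^2$.
\begin{itemize}
\item For $1\le i\le k$, class $i$ consists of $Ms^{2(k-i)}$ machines of speed
$s^{i-1}$.
\item Each vertex of $V_i$ becomes a \emph{group} of $s^{2(k-i)}$ jobs of size
$s^{i-1}$.
\item For each edge from $v\in V_i$ to $w\in V_{i+1}$, all jobs of $v$ precede
all jobs of $w$.
\end{itemize}
The number of machines satisfies $m\le ns^{2k}$, and therefore
\begin{equation}\label{eq:m}
\log m=O(k^{4+\xi}\log N).
\end{equation}

\subsubsection{Completeness}
A block has at most $M$ vertices. Run the jobs of $V_{i,j}$ on distinct
machines of class $i$ during $[i+j-1,\,i+j)$. Their immediate successors lie in
blocks $V_{i+1,j'}$ with $j'\ge j$, and start at time $i+j$ or later. The
schedule is feasible and non-preemptive, and its makespan is less than $2k$.

\subsubsection{Soundness}
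\begin{lemma}\label{lem:sound}
In the NO case every schedule, preemptive or not, has makespan at least
$k(k-1)/16$.
\end{lemma}
\begin{proof}
We may assume that the makespan is at most $k^2$. A group starts when its first
job starts. Let $a_i$ be the $(n/4)$-th smallest starting time of a group of
$V_i$, and fix $i<k$.

Fewer than $n/4$ groups of $V_i$ start before $a_i$. Also, fewer than $n/4$ of
them are unfinished at time $a_{i+1}$. Otherwise, by mixing, one of these would
precede one of the $n/4$ groups of $V_{i+1}$ that start by that time. So at
least $n/2$ groups of $V_i$ are processed entirely within $[a_i,a_{i+1}]$.

During the whole schedule, a job of layer $i$ receives at most
$k^2s^{i-2}=s^{i-1}/2$ work from the classes below $i$. This is half its size.
Hence classes $i,\dots,k$ perform at least $(n/4)s^{2k-i-1}$ work in
$[a_i,a_{i+1}]$. Their total speed is
$\sum_{l\ge i}Ms^{2k-l-1}\le2Ms^{2k-i-1}$. It follows that
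$a_{i+1}-a_i\ge n/(8M)=k/16$. Sum over $i<k$. \qed
\end{proof}

\subsection{Unit Jobs and Total Completion Time}
Replace each job of size $s^{i-1}$ by a chain of $s^{i-1}$ unit jobs. In the
YES case, run the chain where the job ran. Any schedule of the new instance is
a preemptive schedule of the old one, so Lemma~\ref{lem:sound} still applies.

The number of unit jobs is $J=\sum_ins^{2k-i-1}\le kMs^{2k-2}$. For the total
completion time, add $J$ further unit jobs, each preceded by all the original
ones. In the YES case class $1$ processes them in $k$ more units of time, so
$\sum_jC_j\le6kJ$. In the NO case $\sum_jC_j\ge Jk(k-1)/16$.

\begin{proof}[of Theorem~\ref{thm:main} and Corollary~\ref{cor:const}]
In all variants the optima in the two cases differ by a factor of at least
$(k-1)/96$, and the reduction takes time $N^{O(k^{4+\xi})}$. Taking $k$ to be a
large constant gives NP-hardness of every constant factor. Together with the
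remark after Theorem~\ref{thm:kpartite}, this proves the corollary.

For the theorem, let $\epsilon$ be its parameter, and choose $\xi=\epsilon$ and
$k=\lceil(\log N)^{1/\epsilon}\rceil$. The reduction then takes
quasi-polynomial time, and \eqref{eq:m} gives $\log m=O(k^{4+2\epsilon})$.
Since $(4+2\epsilon)(1/4-\epsilon)<1$, we have
$(\log m)^{1/4-\epsilon}=o(k)$. An algorithm with this ratio would separate the
two cases for large $N$, and so decide 3SAT in quasi-polynomial time. \qed
\end{proof}

\section{Discussion}\label{sec:disc}
Theorem~\ref{thm:main} and the known algorithms place the approximability of
\Qprec{} between two powers of $\log m$. We do not determine the exponent. The
fourth power in our construction has two sources. The score has to spread over
$k$ values, which needs $d\beta\gtrsim k^2$. The $\sqrt d$ masks of one step
have to move it by only a $1/k$ fraction of its spread, which needs
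$\beta\sqrt d\lesssim\sqrt{d\beta}/k$, that is, $\beta\lesssim k^{-2}$.
Retuning the parameters therefore does not improve this analysis, but we do not
prove that other constructions face the same limit.

It would also be interesting to obtain a polylogarithmic lower bound assuming
only $\mathrm P\ne\mathrm{NP}$. With the present approach this would require
words of length $(\log N)^{\Omega(1)}$ that can be described by $O(\log N)$
bits.

\appendix
\section{Proof of Theorem~\ref{thm:bip}}\label{app:bip}
We use the following form of the hardness of uniform sparsest cut. It is the
only recent result on which our proofs depend. We write $w(\partial S)$ for the
weight of the edges leaving $S$. Constant factors in the NO case can be
absorbed into $h$.

\begin{theorem}[\cite{Ope26}, as extracted in {\cite[Lemma 3]{Bon26}}]
\label{thm:cut}
Let $\eta=1/40000$. For every integer $h\ge1$ there are a constant $K$ and a
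polynomial-time reduction from 3SAT to graphs on $\nu$ vertices, with
nonnegative rational edge weights of total at most $K$, such that:
\begin{itemize}
\item YES Case: some $S^*$ with $\eta\nu\le|S^*|\le(1-\eta)\nu$ has
$w(\partial S^*)\le1$.
\item NO Case: every vertex set $S$ of density $x$ has
$w(\partial S)\ge h\,x(1-x)$.
\end{itemize}
\end{theorem}
Passing to words over an alphabet in which edges are repeated according to
their weight, and scoring them by a side of the cut, follows Jansen and
Ohnesorge~\cite{JO26}. We include a complete argument for the statement that we
need.

\subsubsection{Reduction}
Assume $\theta,\delta<1$. Let $h\ge2/\eta$ be large in terms of $\theta$ and
$\delta$. Round all weights up to multiples of $1/\nu^2$. This preserves the NO
case and gives $w(\partial S^*)\le2$ in the YES case. Increase $K$ to an
integer that bounds the new total weight.

Let $Y$ be the multiset with $\nu^2w_e$ copies of each edge $e$ and $hK\nu$
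loops at each vertex. Then $|Y|=\nu^2L$, where $hK\le L\le2hK$. Each member of
$Y$ has two \emph{ends}, and $Y'$ denotes the set of all ends. An end is
adjacent to $y\in Y$ if its vertex is incident with $y$.

For a vertex set $S$ of density $x$, let $\alpha(S)$ be the density of the ends
located in $S$. Let $\alpha^+(S)$ be the density of the members of $Y$ incident
with $S$. At most a $1/h$ fraction of $Y$ is not a loop, so
\begin{equation}\label{eq:alpha}
|\alpha(S)-x|\le\frac1h,\qquad|\alpha^+(S)-x|\le\frac1h,\qquad
\alpha^+(S)-\alpha(S)=\frac{w(\partial S)}{2L}.
\end{equation}
Put $r=hK^2$ and $g=\lceil K(1+16\ln(1/\delta))\rceil$. The graph $H$ has sides
$U=(Y')^r$ and $W=Y^r$. Two words are joined if they are adjacent in all but at
most $g$ coordinates. Since $r$ is a constant, $H$ has polynomial size.

\subsubsection{Completeness}
Score a word of $U$ by its number of ends in $S^*$. The score of a uniform word
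is binomial with success probability $\alpha(S^*)\in[\eta/2,1-\eta/2]$. By (F3)
it takes each value with probability at most $\kappa=O(1/(K\sqrt h))$. Thus
$g\kappa=O(\ln(e/\delta)/\sqrt h)$, with an absolute implied constant. Choose
an integer $t$ such that the set $X$ of words with score at least $t$ has
density within $\kappa$ of $1/2$.

Every neighbour of $X$ has at least $t-g$ coordinates incident with $S^*$. Take
a uniform word of $W$ and choose a random end of each coordinate. This gives a
uniform word of $U$. The number of coordinates incident with $S^*$ equals the
score of this word plus a variable $\Delta\ge0$. By \eqref{eq:alpha},
$\E\Delta=r\,w(\partial S^*)/(2L)\le K\le g$. So $\Delta\le2g/\theta$ except
with probability $\theta/2$, and the neighbourhood of $X$ has density at most
\[
\frac12+\kappa+\Big(g+\frac{2g}\theta\Big)\kappa+\frac\theta2 .
\]
For large $h$ this is at most $1/2+\theta$, and also $\kappa\le\theta$.

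\subsubsection{Soundness}
We check the hypothesis of Lemma~\ref{lem:product} for the graph between $Y'$
and $Y$. Put $\phi=1/(8K)$. For a set $B$ of density $\alpha$, apply (F2) with
$f=\phi(\mathbf 1_B-\alpha)$. Since $e^z\le1+z+z^2$ for $|z|\le1$, we get
\begin{equation}\label{eq:event}
p(B)\le\alpha+\KL(p)/\phi+\phi\,\alpha(1-\alpha).
\end{equation}
Let $B\subseteq Y'$ and $T\subseteq Y$ be sets not joined by an edge. Let $S$
be the set of vertices that carry an end in $B$, and let $x$ be its density. We
may enlarge $B$ to all ends located in $S$, and $T$ to all members of $Y$ not
incident with $S$. Their densities are then $\alpha(S)$ and $1-\alpha^+(S)$. By
\eqref{eq:alpha} and \eqref{eq:event},
\[
p(B)+q(T)-1\le8K\big(\KL(p)+\KL(q)\big)+\frac{x(1-x)+1/h}{4K}
-\frac{w(\partial S)}{2L}.
\]
In the NO case $w(\partial S)/(2L)\ge x(1-x)/(4K)$. So
Lemma~\ref{lem:product} applies with $c=8K$ and $a=1/(4hK)$. Any two subsets of
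$U$ and $W$ of density at least $\delta$ therefore contain words with at most
$K/4+16K\ln(1/\delta)\le g$ non-adjacent coordinates. Hence $H$ is
$\delta$-mixing. \qed

\end{document}
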